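# PERTURBATION THEORY FOR THE WHOLE LYAPUNOV SPECTRUM OF A TORAL MAP: EXTENSION OF A RESULT OF RUELLE.

Claude

*Autonomous unpublished manuscript*

> *Abstract. We perturb the product of a semisimple ergodic toral automorphism and a Diophantine translation, without assuming that volume is preserved. For an open dense set of directions of perturbation, every individual Lyapunov exponent has an asymptotic expansion to all orders. The second order coefficients are the Lyapunov exponents of an explicit linear stochastic differential equation.*

Let $F_a$ be a smooth family of diffeomorphisms of $\mathbf T^m\times\mathbf T^d$ with $F_0=(\Phi,J)$, where $\Phi$ is an ergodic automorphism and $J$ a translation. Ruelle [16], extending Shub and Wilkinson [20], treated the case where $\Phi$ is hyperbolic, $d=1$, and $F_a$ preserves volume. For each exponent of $F_0$, he expanded to second order the *sum* of the *integrated* exponents of $F_a$ which issue from it. This leaves open how a multiple exponent splits.

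We determine the splitting to all orders in $a$, for any multiplicity, and for every ergodic $u$-Gibbs state of a possibly dissipative family (Theorem 1). For generic directions the spectrum is then simple and does not contain $0$, whatever the central dimension (Corollary 9). Remark 15(c) of [16] gives heuristic dissipative formulas and asks whether SRB measures exist. For Diophantine $J$ we prove the formulas, and obtain SRB measures unless the central exponent vanishes to all orders (Corollary 10). At a Jordan block the splitting is a fractional power of $a$ (Theorem 11).

Earlier expansions for diffeomorphisms concern the sum of the exponents in a bundle of a dominated splitting. See Saghin, Valenzuela-Henríquez and Vásquez [19], and, for Anosov maps, Marin, Bonetto and Corsi [13]. Dolgopyat [10] differentiated $u$-Gibbs states at rapidly mixing elements of Anosov actions, and expanded the central exponent near time-one maps of geodesic flows on negatively curved surfaces. Here no domination separates the exponents that we compute, and $F_0$ is not mixing when $d>0$. Marin, Obata and Poletti [14] find open sets with simple spectrum near certain partially hyperbolic maps, without asymptotics.

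Our scheme of correctors and Poisson equations comes from the theory of independent random maps: see Dolgopyat and Krikorian [11], and especially Sadel and Schulz-Baldes [18]. Weakly coupled $2\times2$ cocycles over a fixed mixing base are treated in [8], [17]. In our problem the base and its invariant measures move with $a$. We control this with cones in Fourier space, an idea familiar from anisotropic function spaces [4].

**Notation.**

Write $\xi=(x,y)$ and $Jy=y+\alpha$; we allow $d=0$. The family $F_a$ is $C^\infty$ in $(a,\xi)$, and
$$F_a=F_0\circ g_a,\qquad g_a=\mathrm{id}+aX+O(a^2),\qquad S=DX .$$
Let $\omega_1,\dots,\omega_m$ be the eigenvalues of $\Phi$ divided by their moduli, and $\omega^l=\prod\omega_i^{l_i}$. Our Diophantine condition is that, for some $c,C>0$,
$$|e^{2\pi ip\cdot\alpha}\omega^l-1|\ge c(|p|+|l|)^{-C}\qquad(p\in\mathbf Z^d\setminus\{0\},\ l\in\mathbf Z^m).\tag{D}$$
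It is empty if $d=0$, and holds for almost every $\alpha$.

Let $D_0$ be the matrix of $F_0$, with exponents $\lambda_1>\lambda_2>\cdots$ and corresponding spectral subspaces $\mathcal E_r$ of dimension $m_r$. Given $r$, put
$$D_r=D_0|\mathcal E_r,\qquad \mathcal E_+=\bigoplus_{i<r}\mathcal E_i,\qquad \mathcal E_-=\bigoplus_{i>r}\mathcal E_i .$$
We write matrices in blocks accordingly, so that $S_{r+}$ maps $\mathcal E_+$ to $\mathcal E_r$. The traces of the diagonal blocks of $S$ are $\tau^+,\tau^r,\tau^-$. Set
$$S_n=D_0^{-n}(S\circ F_0^n)D_0^n,\qquad B_n=(S_n)_{rr},\qquad u^\circ=u-\int u\,dx,$$
$$\sigma(u,w)=\sum_{n\in\mathbf Z}\int d\xi\,(u^\circ\circ F_0^n)\,w^\circ,\qquad L_r=-\tfrac12\sigma(\tau^r,\tau^r)-\sigma(\tau^r,\tau^+).$$

If $D_r$ is semisimple (diagonalizable over $\mathbf C$), choose a scalar product on $\mathcal E_r$ making $K=e^{-\lambda_r}D_r$ orthogonal. Let $\mathcal K$ be the closed group generated by $K$, and $[\cdot]$ the average under simultaneous conjugation by $\mathcal K$. Define
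$$\Sigma_r=\sum_{n\in\mathbf Z}\int d\xi\,[B_n^\circ\otimes B_0^\circ],\qquad M_r=-\sum_{n\in\mathbf Z}\int d\xi\,[B_n^\circ]\,\tau^+ .$$
All these series converge absolutely, by the proof of Proposition 5. The tensor $\Sigma_r$ is symmetric and nonnegative, being the limit of $n^{-1}\int d\xi\,[(B_1^\circ+\dots+B_n^\circ)^{\otimes2}]$.

Let $\beta$ be the Brownian motion in $\operatorname{End}\mathcal E_r$ with covariance $\Sigma_r$. Denote by $\Lambda_{r,1}\ge\dots\ge\Lambda_{r,m_r}$ the Lyapunov exponents of the Itô equation
$$d\Xi=(d\beta+M_r\,dt)\,\Xi,\qquad \Xi_0=1.\tag{1}$$
Call $\Sigma_r$ *nondegenerate* if it is positive definite on the linear forms on $\operatorname{End}\mathcal E_r$ which vanish at the identity.

A *$u$-Gibbs state* of $F_a$ is an invariant probability measure $\mu$ with absolutely continuous conditional measures on strong unstable leaves. For $a$ small and $\mu$ ergodic, $\lambda_{r,1}\ge\dots\ge\lambda_{r,m_r}$ denote the exponents of $(F_a,\mu)$ close to $\lambda_r$. The sign $\sim$ means that, for every $n$, stopping the series before the term in $a^n$ leaves an error $O(|a|^n)$, uniformly in the measure.

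**1. Theorem.**

*Assume* (D). *The following expansions hold for all ergodic $u$-Gibbs states of $F_a$, with coefficients independent of the state.*

(a) *For every $r$,*
$$\sum_{j=1}^{m_r}\lambda_{r,j}\sim m_r\lambda_r+a^2L_r+\sum_{n\ge3}a^nL_r^{(n)} .$$

(b) *If $D_r$ is semisimple and $\Sigma_r$ is nondegenerate, then for every $j$*
$$\lambda_{r,j}\sim\lambda_r+a^2\Lambda_{r,j}+\sum_{n\ge3}a^n\Lambda_{r,j}^{(n)},$$
*and $\Lambda_{r,1}>\dots>\Lambda_{r,m_r}$.*

Recall that $u$-Gibbs states exist, and that their ergodic components are $u$-Gibbs states ([5], Section 11.2). An invariant volume is a $u$-Gibbs state. In the volume preserving case the expansions therefore hold at almost every point, with no ergodicity assumption.

**2. Reduction to one block.**

Fix $r$ and $1\le j\le m_r$. If $j<m_r$, assume that $D_r$ is semisimple.

Consider the matrices $G$ whose only nonzero blocks are $G_{r+},G_{-+},G_{-r}$, and call them *lower*. Give them a Euclidean norm for which $G\mapsto D_0GD_0^{-1}$ is a strict contraction, and let $\mathcal G$ be the closed unit ball. For small $a$ and $G\in\mathcal G$, Gaussian elimination gives a unique smooth factorization
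$$(1+G)^{-1}Dg_a(\xi)(1+G)=(1+H)Q,$$
where $H$ is lower and $Q$ preserves $\mathcal E_+$ and $\mathcal E_+\oplus\mathcal E_r$. Thus
$$DF_a(\xi)(1+G)=(1+G')D_0Q,\qquad 1+G'=D_0(1+G)(1+H)D_0^{-1}.\tag{2}$$
Write $Dg_a=1+aS+a^2S'+O(a^3)$, and let a tilde denote conjugation, as in $\tilde S=(1+G)^{-1}S(1+G)$. Comparing blocks gives
$$H=a\tilde S_{\rm lower}+O(a^2),\qquad Q_{rr}=1+a\tilde S_{rr}+a^2(\tilde S'_{rr}-\tilde S_{r+}\tilde S_{+r})+O(a^3).\tag{3}$$

Put $C_a(\xi,G)=D_rQ_{rr}$. The maps $G\mapsto G'$ contract $\mathcal G$ uniformly, so they have a continuous invariant section $G_a(\xi)$. Along this section, (2) conjugates $DF_a$ to a block triangular cocycle. The spectrum of such a cocycle is the union of the spectra of its diagonal blocks. Hence the $\lambda_{r,i}$ are the exponents of $C_a(\xi,G_a(\xi))$.

Let $Y$ be the Grassmannian of $j$-planes $V\subset\mathcal E_r$, and $Z=\mathbf T^d\times\mathcal G\times Y$. When $j=m_r$, $Y$ is a point and $\mathcal K$ plays no role. On $\mathbf T^m\times Z$ define
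$$\hat F_a(\xi,G,V)=(F_a\xi,\,G',\,C_aV),\qquad \hat g_a=\hat F_0^{-1}\hat F_a .$$
We have $\hat F_0=\Phi\times T$, where $T$ is a product of isometries and a linear contraction. Composition with $T$ therefore does not increase the $C^q$ norms $\|\cdot\|_q$.

For a basis $v=(v_1,\dots,v_j)$ of $V$, put $f_*(v)=\log|v_1\wedge\dots\wedge v_j|$. The difference $f_*(C_av)-f_*(v)$ is a smooth function on $\mathbf T^m\times Z$.

Finally, let $e_k=e^{2\pi ik\cdot x}$ and let $A$ be the transpose of $\Phi$. Split $k=k^u+k^{cs}$ along the expanding spectral subspace of $A$ and its spectral complement, and set
$$\mathcal C_\delta=\{k\in\mathbf Z^m:\ |k^{cs}|\le\delta|k^u|\}.$$

**3. Proposition.**

*There is $a_0>0$ such that, for $|a|\le a_0$, every $u$-Gibbs state $\mu$ lifts to an $\hat F_a$-invariant probability measure $\nu$ with*
$$\nu\big(f_*(C_av)-f_*(v)\big)=\lambda_{r,1}+\dots+\lambda_{r,j},\tag{4}$$
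$$|\nu(b\cdot e_k\circ g_s)|\le \mathrm{const}_q\,\|b\|_q\,(1+|k|)^{-q}.\tag{5}$$
*Here $q\ge0$, $b\in C^\infty(\mathbf T^m\times Z)$, $k\in\mathcal C_1$ and $|s|\le a_0$ are arbitrary, and the constants do not depend on $a,s,\mu$. If $\mu$ is not ergodic, the exponents in* (4) *are integrated.*

Split $\mathbf R^m=\mathcal E^u\oplus\mathcal E^{cs}$ according to $\Phi$, and put $W=\mathcal E^{cs}\times Z$. Lift $\hat F_a$ to a map $(u,w)\mapsto(\hat F^u,\hat F^w)$ of $\mathcal E^u\times W$. Its derivatives of each order are bounded, and $\partial_w\hat F^u$, $\partial_u\hat F^w$ are $O(a)$. With adapted norms and the product metric on $W$, we have at $a=0$
$$\|(\partial_u\hat F^u)^{-1}\|<\theta<1,\qquad\|\partial_w\hat F^w\|<\theta',\qquad\theta\theta'<1 .$$

Fix a small $c_1>0$, then take $a_0$ small. The graph of a map $\gamma:\mathcal E^u\to W$ with $\|D\gamma\|\le c_1$ is sent to the graph of a map $\gamma'$ with the same bound. The inverse $\varphi$ of $u\mapsto\hat F^u(u,\gamma(u))$ satisfies $\|D\varphi\|\le\theta$. Differentiating $\gamma'(\hat F^u(u,\gamma))=\hat F^w(u,\gamma)$ covariantly $i\ge2$ times gives
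$$D^i\gamma'=(\partial_w\hat F^w-D\gamma'\,\partial_w\hat F^u)\,D^i\gamma\,(D\varphi)^{\otimes i}+\cdots,$$
where the omitted terms are bounded in terms of derivatives of order $<i$. The coefficient of $D^i\gamma$ has norm at most $\theta'\theta^i<1$. We can thus choose $c_2,c_3,\dots$ successively, independently of $a$, so that the set $\mathcal W$ of graphs with $\|D^i\gamma\|\le c_i$ for all $i\ge1$ is invariant.

For fixed $V$, the set $\{(\xi,G_a(\xi),V)\}$ over a strong unstable leaf belongs to $\mathcal W$. Indeed, Hadamard's construction obtains the leaf through $\xi$ as the limit of the $n$-th images of constant graphs through $F_a^{-n}\xi$. Carry out this construction with $\hat F_a$. The $G$-components converge to $G_a$, and replacing the $Y$-components by the constant $V$ preserves the bounds.

A measure $\rho(u)\,du$ on a graph of $\mathcal W$ is sent to one with density $\rho'=(\rho\circ\varphi)|\det D\varphi|$, and
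$$\|D^i\rho'\|_{L^1}\le\theta^i\|D^i\rho\|_{L^1}+\mathrm{const}_i\sum_{l<i}\|D^l\rho\|_{L^1}.$$
By induction on $i$, the iterates $\rho_n$ of a smooth compactly supported probability density satisfy $\limsup_n\|D^i\rho_n\|_{L^1}\le\mathrm{const}_i$, with constants independent of $\rho$.

On a graph of $\mathcal W$ write $e_k\circ g_s=e^{i\Theta(u)}$. Then
$$D\Theta=2\pi k|_{\mathcal E^u}+O((c_1+a_0)|k|),$$
and the higher derivatives are $O(|k|)$. For $0\ne k\in\mathcal C_1$, the norm of $k|_{\mathcal E^u}$ is comparable to $|k|$. So, with $c_1,a_0$ small, the derivative of $\Theta$ in some constant direction is at least $\mathrm{const}\,|k|$. Integrating by parts $q$ times bounds
$$\limsup_n\Big|\int b\,e^{i\Theta}\rho_n\,du\Big|$$
by the right side of (5). Approximation in $L^1$ extends this bound to every probability density $\rho$.

Let $dV$ be the rotation invariant probability on $Y$, and $\mu'$ the image of $\mu\times dV$ under $(\xi,V)\mapsto(\xi,G_a(\xi),V)$. Then $\mu'$ is an average of measures $\rho\,du$ on graphs of $\mathcal W$. Take for $\nu$ a weak limit point of $n^{-1}\sum_{i<n}(\hat F_a^i)_*\mu'$. Fatou's lemma gives (5).

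The Birkhoff sums of $f_*(C_av)-f_*(v)$ measure the growth of volume in $V$. By Oseledets' theorem, the growth rate for almost every $(\xi,V)$ is the sum of the $j$ largest exponents. Bounded convergence gives (4). ∎

**Notation.**

From now on $\nu$ is given by Proposition 3. Let $\mathcal A$ be the space of formal series $\phi=\sum_k\phi_ke_k$, with $\phi_k\in C^\infty(Z)$, such that:

(i) for some $p$ and all $q$, $\|\phi_k\|_q=O((1+|k|)^p)$;

(ii) for all $q$ and $\delta>0$, $\|\phi_k\|_q$ decreases faster than any power of $|k|$ outside $\mathcal C_\delta$.

This space contains the smooth functions. It is stable under differentiation and under $U\phi=\phi\circ\hat F_0$. It is also stable under multiplication by smooth functions: if $k\notin\mathcal C_\delta$, then either $|l|\ge\mathrm{const}_\delta|k|$, or else $k-l\notin\mathcal C_{\delta/2}$ and $|k-l|\ge|k|/2$.

By (5) and (ii), the series $\nu(\phi)=\sum_k\nu(\phi_ke_k)$ converges absolutely and is bounded uniformly in $a$ and $\mu$. The same bounds show that $\nu(P\phi)=\sum_k\nu(P(\phi_ke_k))$ for any differential operator $P$ with smooth coefficients.

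Define differential operators $P_n$, and a $\mathcal K$-invariant function $\langle\phi\rangle$ on $Y$, by
$$P_n\phi=\frac1{n!}\,\partial_a^n(\phi\circ\hat g_a)\Big|_{a=0},\qquad\langle\phi\rangle(V)=\int dy\int_{\mathcal K}d\kappa\;\phi_0(y,0,\kappa V).$$
Note that $\langle U\phi\rangle=\langle\phi\rangle$.

**4. Corollary.**

*For $\psi\in\mathcal A$,*
$$\nu(\psi-U\psi)\sim\sum_{n\ge1}a^n\,\nu(P_nU\psi).$$

Invariance gives $\nu(\psi_ke_k)=\nu((\psi_ke_k)\circ\hat F_a)$. Apply Taylor's formula to the integrand. The remainder of order $n$ is $a^n/n!$ times an average, over $s$ between $0$ and $a$, of
$$\partial_s^n\big((\psi_ke_k)\circ\hat F_s\big)=b_{k,s}\cdot e_{Ak}\circ g_s,\qquad\|b_{k,s}\|_q\le\mathrm{const}\,(1+|k|)^n\|\psi_k\|_{n+q}.$$
Its $\nu$-integral decreases faster than any power of $|k|$, uniformly in $a,s,\mu$. This follows from (i) and (5) if $Ak\in\mathcal C_1$, and from (ii) otherwise. Summing over $k$ proves the claim. ∎

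**5. Proposition.**

*Let $\phi\in\mathcal A$. The series $\sum_{n\ge0}z^nU^n(\phi-\langle\phi\rangle)$ satisfies* (i) *and* (ii) *uniformly for $0\le z<1$. As $z\to1$, its coefficients converge in $C^\infty(Z)$. The limit $R\phi\in\mathcal A$ satisfies*
$$R\phi-UR\phi=\phi-\langle\phi\rangle .$$

First let $k\ne0$. The $k$-th coefficient of $U^n\phi$ is $\phi_{A^{-n}k}\circ T^n$, so it suffices to bound $\sum_n\|\phi_{A^{-n}k}\|_q$. Katznelson's lemma [12] states that, for ergodic $\Phi$, the components of $k\in\mathbf Z^m\setminus\{0\}$ in the contracting and in the expanding subspace of $A$ both have norm at least $\mathrm{const}\,|k|^{-m}$. Hence there are $\vartheta>1$ and $n_k=O(\log(2+|k|))$ such that
$$A^{-n}k\notin\mathcal C_1,\qquad|A^{-n}k|\ge\vartheta^n|k|\qquad(n\ge n_k).$$
By (ii), the sum over $n\ge n_k$ decreases faster than any power of $|k|$.

For $n<n_k$, $|A^{-n}k|$ is bounded by a fixed power of $2+|k|$. This gives (i), with an exponent independent of $q$. Moreover, for all $n\ge0$,
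$$|A^{-n}k^{cs}|\ge\mathrm{const}\,(1+n)^{-m}|k^{cs}|,\qquad|A^{-n}k^u|\le\mathrm{const}\,\vartheta^{-n}|k^u|,$$
after decreasing $\vartheta$ if necessary. If $k\notin\mathcal C_\delta$, the vectors $A^{-n}k$ with $n<n_k$ therefore avoid a fixed cone $\mathcal C_{\delta'}$ and have norm at least $\mathrm{const}\,|k|^{1/2}$. This gives (ii).

Now let $k=0$, and put $\chi=\phi_0|_{G=0}$. The functions $(\phi_0-\chi)\circ T^n$ tend to zero exponentially in each $C^q$ norm, so only $\chi$ remains.

Decompose $\chi$ according to the characters of the compact abelian Lie group $\mathbf T^d\times\mathcal K$. The characters of $\mathcal K$ are monomials in the eigenvalues. So $T$ multiplies each component by a number $\zeta=e^{2\pi ip\cdot\alpha}\omega^l$, where we take the shortest $l$ representing the character. Since $\chi$ is smooth, the $C^q$ norms of its components decrease faster than any power of $|p|+|l|$.

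The value $\zeta=1$ occurs only for the trivial character, whose component is $\langle\phi\rangle$. For the other characters, $|1-\zeta|$ is bounded below by a constant times a negative power of $|p|+|l|$. If $p\ne0$, this is (D). If $p=0$, it is Baker's theorem [3]: for fixed nonzero algebraic numbers $\omega_i$, either $\omega^l=1$ or $|\omega^l-1|\ge c|l|^{-C}$. Since $|1-z\zeta|\ge|1-\zeta|/2$, we may divide the components by $1-z\zeta$ and let $z\to1$. ∎

Taking $\psi=R\phi$ in Corollary 4 gives the following.

**6. Corollary.**

*For $\phi\in\mathcal A$,*
$$\nu(\phi)\sim\nu(\langle\phi\rangle)+\sum_{n\ge1}a^n\,\nu(P_nUR\phi).\qquad∎$$

**Notation.**

Let $f(v)$ be either $f_*(v)$, or a smooth $\mathcal K$-invariant function of the plane $V$ spanned by $v$. For $B,B'\in\operatorname{End}\mathcal E_r$, the expressions
$$f_1(B)=df_v(Bv),\qquad f_2(B,B')=d^2f_v(Bv,B'v)$$
depend only on $V$. The generator of the process $\Xi_tv$ given by (1) is
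$$\mathcal Lf=\tfrac12f_2(\Sigma_r)+f_1(M_r).$$

**7. Proposition.**

*There are $\chi_n\in\mathcal A$, independent of $a$ and $\mu$, such that*
$$\nu\big(f(C_av)-f(D_rv)\big)\sim a^2\,\nu(\mathcal Lf)+\sum_{n\ge3}a^n\,\nu(\chi_n).$$
*If $j=m_r$ and $f=f_*$, this holds with the constant $L_r$ in place of $\mathcal Lf$, whether or not $D_r$ is semisimple.*

Since $f(D_rv)-f(v)$ is constant, the integrand equals $f(Q_{rr}v)-f(v)$. By (3), its Taylor series is $a\phi+a^2\phi'+\cdots$, where
$$\phi=f_1(\tilde S_{rr}),\qquad\phi'=f_1(\tilde S'_{rr}-\tilde S_{r+}\tilde S_{+r})+\tfrac12f_2(\tilde S_{rr},\tilde S_{rr}).$$
The matrices $S$ and $S'$ are derivatives of periodic vector fields, so they have mean zero. In particular $\langle\phi\rangle=0$.

Apply Corollary 6 to $\phi$, and then to the resulting coefficient of $a^2$. We obtain an expansion of the required form, in which the function multiplying $a^2$ is
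$$\langle\phi'\rangle+\langle P_1UR\phi\rangle=\langle\phi'\rangle+\lim_{z\to1}\sum_{n\ge1}z^n\langle P_1U^n\phi\rangle.\tag{6}$$
The limit is justified by Proposition 5, because the coefficients of $P_1$ have rapidly decreasing Fourier series. It remains to evaluate (6).

We have $U^n\phi=f_1((\tilde S_n)_{rr})$. At $G=0$, the vector field $P_1$ has components $X$, $S_{\rm lower}$ and $B_0v$ along $\xi$, $G$ and $v$. Integrating the $\xi$-derivative by parts, we find
$$\langle P_1U^n\phi\rangle=\Big\langle f_2(B_n,B_0)+f_1\Big(-B_n\operatorname{Tr}S+(S_n)_{r-}S_{-r}-S_{r+}(S_n)_{+r}+B_nB_0\Big)\Big\rangle.\tag{7}$$

Each $S_n$ is the derivative of the periodic field $D_0^{-n}X\circ F_0^n$. Periodic functions satisfy $\int\partial_iu\,\partial_lw=\int\partial_lu\,\partial_iw$. Hence, for every constant matrix $\Pi$,
$$\int d\xi\;S_n\Pi S_{n'}=\int d\xi\;S_n\operatorname{Tr}(\Pi S_{n'}).\tag{8}$$
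Take for $\Pi$ the spectral projections on $\mathcal E_-$, $\mathcal E_+$ and $\mathcal E_r$. Under the integral, the argument of $f_1$ in (7) becomes
$$B_n(-\operatorname{Tr}S+\tau^-+\tau^r)-B_0\,(\tau^+\circ F_0^n)=-B_n\tau^+-B_0\,(\tau^+\circ F_0^n).$$
In the same way,
$$\langle\phi'\rangle=\big\langle\tfrac12f_2(B_0,B_0)-f_1(B_0)\tau^+\big\rangle .$$

The operator $U$ raises the indices in $f_1(B_n)$ and $f_2(B_n,B_{n'})$ by one, and preserves $\langle\cdot\rangle$. Thus
$$\langle f_1(B_0)\,\tau^+\circ F_0^n\rangle=\langle f_1(B_{-n})\tau^+\rangle,\qquad\langle f_2(B_n,B_0)\rangle=\langle f_2(B_{-n},B_0)\rangle,$$
and (6) equals
$$\lim_{z\to1}\sum_{n\in\mathbf Z}z^{|n|}\big\langle\tfrac12f_2(B_n,B_0)-f_1(B_n)\tau^+\big\rangle.\tag{9}$$
If $j=m_r$ and $f=f_*$, then $f_1(B)=\operatorname{Tr}B$ and $f_2(B,B')=-\operatorname{Tr}BB'$. By (8), the bracket in (9) is then $-\int d\xi\,(\tau^r\circ F_0^n)(\tfrac12\tau^r+\tau^+)$.

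In either case, split $S=S^\circ+\int S\,dx$. The cross terms vanish on integration over $x$. The part $\int S\,dx$ is a Fourier series in $y$ without constant term. It contributes a combination, with coefficients rapidly decreasing in $p\ne0$, of the sums
$$\sum_{n\in\mathbf Z}z^{|n|}\zeta^n=\frac{1-z^2}{|1-z\zeta|^2}\le\frac{4(1-z^2)}{|1-\zeta|^2}.$$
Here $\zeta$ is $e^{2\pi ip\cdot\alpha}$ times a quotient of two eigenvalues of $K$, or just $e^{2\pi ip\cdot\alpha}$ in the case of traces. By (D), this contribution tends to zero. The contribution of $S^\circ$ is $\mathcal Lf$, respectively $L_r$. ∎

**8. Proof of Theorem 1.**

We may assume $a\ne0$. We claim that for each $\phi\in\mathcal A$ there are a constant $c(\phi)$ and elements $\phi^{(n)}\in\mathcal A$, independent of $a$ and $\mu$, with
$$\nu(\phi)\sim c(\phi)+\sum_{n\ge1}a^n\,\nu(\phi^{(n)}).\tag{10}$$
If $j=m_r$, this is Corollary 6.

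Let $j<m_r$, under the hypotheses of (b). The group $GL(\mathcal E_r)$ acts transitively on $Y$, and scalars act trivially. Nondegeneracy therefore makes $\mathcal L$ an elliptic operator on the compact connected manifold $Y$, and it has no term of order zero. By the maximum principle and the Fredholm alternative, $\mathcal L$ has a unique stationary probability measure $\pi$, and
$$\langle\phi\rangle=\pi(\langle\phi\rangle)+\mathcal Lh$$
for some smooth $h$. As $\mathcal L$ commutes with $\mathcal K$, we may take $h$ to be $\mathcal K$-invariant.

For $f=h$, the left side in Proposition 7 is $\nu(h\circ\hat F_a-h)=0$. Dividing by $a^2$ gives
$$\nu(\mathcal Lh)\sim-\sum_{n\ge1}a^n\nu(\chi_{n+2}).$$
Together with Corollary 6, this proves (10) with $c(\phi)=\pi(\langle\phi\rangle)$.

Now substitute (10) repeatedly into its own right side. Each substitution gains a power of $a$, and only finitely many elements of $\mathcal A$ occur up to a given order. Hence every $\nu(\phi)$ has an asymptotic expansion with constant coefficients, starting with $c(\phi)$.

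Apply this to Proposition 7 with $f=f_*$, using (4) and $f_*(D_rv)=f_*(v)+j\lambda_r$. For $j=m_r$ we obtain (a). In case (b) we obtain, for every $j$, a complete expansion
$$\lambda_{r,1}+\dots+\lambda_{r,j}\sim j\lambda_r+a^2\pi(\mathcal Lf_*)+\cdots .$$
By Itô's formula and uniqueness of $\pi$, we have $t^{-1}f_*(\Xi_tv)\to\pi(\mathcal Lf_*)$ almost surely for every $v$. So $\pi(\mathcal Lf_*)=\Lambda_{r,1}+\dots+\Lambda_{r,j}$. Subtracting the expansions for consecutive $j$ gives the expansion in (b).

Finally, $\Xi_t$ normalized to have determinant $1$ is an elliptic diffusion on $SL(\mathcal E_r)$. Its law at time $1$ has full support and finite logarithmic moment. By the theorem of Guivarc'h and Raugi ([7], Part A, Chapters III and IV), products of independent matrices with such a law have simple Lyapunov spectrum. The normalization shifts all exponents equally, so the $\Lambda_{r,j}$ are distinct. ∎

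When $0$ is an exponent of $F_0$, we denote its index by $r=c$.

**9. Corollary.**

*Assume* (D), *and let $\Phi$ be semisimple. Let $\mathcal X$ be the space of all $C^\infty$ vector fields, or the space of divergence free ones. For $X$ in an open dense subset of $\mathcal X$, Theorem* 1(b) *applies to every $r$, and for all small $a\ne0$ every ergodic $u$-Gibbs state of $F_a$ has $m+d$ distinct nonzero exponents. There are also nonempty open subsets on which the $\Lambda_{c,j}$ are all positive, or all negative.*

We must show that the conditions "every $\Sigma_r$ is nondegenerate and no $\Lambda_{c,j}$ vanishes" are open and dense. The tensors $\Sigma_r$ and $M_r$ are continuous in $X$. Where $\Sigma_r$ is nondegenerate, $\pi$ is unique, so $\pi$ and the $\Lambda_{r,j}$ are continuous too. This gives openness.

For density, start from a trigonometric polynomial $X\in\mathcal X$. Add to it finitely many fields
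$$\varepsilon\,w_i\,\frac{\sin(2\pi n_i\eta_i\cdot\xi)}{2\pi n_i},\qquad\eta_i=(k_i,p_i)\in\mathbf Z^{m+d},\quad k_i\ne0,\quad\eta_i\cdot w_i=0 .$$
These are divergence free. The greatest common divisor of the entries of $k$ is invariant under $A$. We can therefore choose the integers $n_i$ so that the $A$-orbits of $\pm n_ik_i$ are disjoint from one another and from the $x$-frequencies of $X$. All cross terms then vanish. With $b_i=(w_i\otimes\eta_i)_{rr}$, the effect is to add
$$\tfrac12\varepsilon^2\sum_i[b_i\otimes b_i]\ \text{ to }\Sigma_r,\qquad-\tfrac12\varepsilon^2\sum_i(\eta_i\cdot w_i^+)[b_i]\ \text{ to }M_r,$$
where $w_i^+$ is the component of $w_i$ in $\mathcal E_+$.

The admissible matrices $w\otimes\eta$ span the traceless matrices. Indeed, a matrix orthogonal to all of them has (after transposition) every admissible $\eta$ as an eigenvector, and so is scalar. Since $\mathcal E_r\ne\mathbf R^{m+d}$, their $rr$ blocks span $\operatorname{End}\mathcal E_r$. A first finite collection of fields thus makes every $\Sigma_r$ positive definite.

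If there is a central block, add a second collection, for which the $\eta_i|\mathcal E_c$ form a basis of $\mathcal E_c^*$. Take the dual basis for the central components of the $w_i$, so that $\sum b_i=1$ on $\mathcal E_c$. By Katznelson's lemma, $\eta_i$ vanishes neither on the unstable nor on the stable subspace. We may thus choose the other components so that $\eta_i\cdot w_i^+=s$ and $\eta_i\cdot w_i=0$, where $s$ is a free parameter.

Changing $s$ leaves $\Sigma_c$ fixed and adds the scalar $-\varepsilon^2s/2$ to $M_c$, hence to every $\Lambda_{c,j}$. For each small $\varepsilon\ne0$, all but finitely many $s\in[0,1]$ give nonzero $\Lambda_{c,j}$. This proves density. Taking $|s|$ large proves the last assertion. ∎

**10. Corollary.**

*Assume* (D). *Suppose that either $m_c=1$ and the series in Theorem* 1(a) *for $r=c$ is not identically zero, or Theorem* 1(b) *applies to $r=c$ and the $\Lambda_{c,j}$ are all positive or all negative. Then, for every small $a\ne0$, $F_a$ has finitely many ergodic SRB measures whose basins cover almost every point. Their exponents are given by Theorem* 1, *and their integrals of any smooth function agree to all orders in $a$.*

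For each small $a\ne0$, Theorem 1 shows that the central exponents of all ergodic $u$-Gibbs states are nonzero and have one common sign. A $C^2$ partially hyperbolic diffeomorphism with this property has finitely many ergodic physical SRB measures; they are $u$-Gibbs states, and their basins have full volume. This is proved in [6], [1] for the negative sign, and in [2], Theorem C, for the positive sign. The last assertion follows from Section 8. ∎

To compare with [16], write
$$L_r=\tfrac12\sigma(\tau^+,\tau^+)-\tfrac12\sigma(\tau^++\tau^r,\tau^++\tau^r).$$
Let $\tau^u,\tau^c,\tau^s$ be the unstable, central and stable traces of $S$. Summing over the corresponding blocks gives
$$L^u=-\tfrac12\sigma(\tau^u,\tau^u),\qquad L^c=-\tfrac12\sigma(\tau^c,\tau^c)-\sigma(\tau^c,\tau^u),\qquad L^s=\tfrac12\sigma(\tau^s,\tau^s)-\sigma(\tau^s,\operatorname{Tr}S).$$
These are the formulas proposed in Remark 15(c) of [16], with the series there read as Abel sums.

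The next theorem shows that semisimplicity is needed in Theorem 1(b).

**11. Theorem.**

*Assume* (D). *Let $D_r=\delta(1+N)$ be a single real Jordan block of size $\ell\ge2$, in a basis where the only nonzero entries of $N$ are $N_{i,i+1}=1$. Let $b$ be the $(\ell,1)$ entry of $S_{rr}$, and suppose $\sigma(b,b)>0$. Then, uniformly over ergodic $u$-Gibbs states,*
$$\lambda_{r,1}=\lambda_r+\gamma_\ell\,\big(\sigma(b,b)\,a^2\big)^{1/(2\ell-1)}+o\big(|a|^{2/(2\ell-1)}\big).$$
*Here $\gamma_\ell>0$ is the top exponent of the equation $u^{(\ell)}=\dot\beta\,u$, with $\dot\beta$ a standard scalar white noise.*

For example, take
$$\Phi=\begin{pmatrix}\Phi_1&\Phi_1\\0&\Phi_1\end{pmatrix},\qquad\Phi_1=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad d=0 .$$
The fields used for Corollary 9 provide divergence free $X$ with $\sigma(b,b)>0$. We obtain smooth families of volume preserving Anosov maps of $\mathbf T^4$ whose top exponent increases like $|a|^{2/3}$. For random equations this power law, and the rescaling used below, are known from Derrida and Gardner [9] and Pinsky and Wihstutz [15].

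**12. Proof of Theorem 11.**

Put $a=\varepsilon^{2\ell-1}$ and $\Delta=\operatorname{diag}(1,\varepsilon^2,\dots,\varepsilon^{2\ell-2})$. Let $E$ be the matrix unit in position $(\ell,1)$, and $\tilde b$ the corresponding entry of $\tilde S_{rr}$. By (3),
$$\Delta^{-1}C_a\Delta=\delta\big(1+\varepsilon\tilde bE+\varepsilon^2N+O(\varepsilon^3)\big).$$
This cocycle has the same exponents as $C_a$. It is smooth in $\varepsilon$ and scalar at $\varepsilon=0$. Sections 3 to 6 therefore apply to it, with parameter $\varepsilon$, $j=1$, and $\mathcal K$ acting trivially on $Y$.

Repeat the proof of Proposition 7. Since $a=O(\varepsilon^3)$, the field $P_1$ has only the component $\tilde bEv$. Also
$$\phi=\tilde b\,f_1(E),\qquad\phi'=f_1(N)+\tfrac12\tilde b^2f_2(E,E).$$
As $E^2=0$, we get $\langle P_1U^n\phi\rangle=f_2(E,E)\int d\xi\,(b\circ F_0^n)\,b$. Hence (6) equals
$$\mathcal Lf=f_1(N)+\tfrac12\sigma(b,b)f_2(E,E).$$
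This is the generator of
$$dv=Nv\,dt+\sigma(b,b)^{1/2}Ev\,d\beta.\tag{11}$$

Take any sequence $\varepsilon\to0$, $\varepsilon\ne0$, with any choice of states. Pass to a subsequence along which the projections of $\nu$ to $Y$ converge to a measure $\pi$. As in Section 8, $\pi(\mathcal Lh)=0$ for all smooth $h$, so $\pi$ is stationary for (11). Moreover, by (4),
$$\varepsilon^{-2}(\lambda_{r,1}-\lambda_r)\to\pi(\mathcal Lf_*).$$

By the Stroock–Varadhan support theorem, the support of the time-one matrix of (11) contains $e^{N+sE}$ for all real $s$. These matrices generate an unbounded subgroup of $SL(\ell,\mathbf R)$.

This group is strongly irreducible. Suppose that the $e^{N+sE}$ permute a finite family of nonzero proper subspaces. By continuity the permutation does not depend on $s$, and it is trivial at $s=0$ because $e^N$ is unipotent. Taking logarithms for small $s$, each subspace is invariant under both $N$ and $E$, which is impossible.

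Furstenberg's theorem ([7], Part A, Chapter III) now says that the top exponent of (11) is positive, and is the almost sure growth rate of every nonzero vector. It therefore equals $\pi(\mathcal Lf_*)$ for every stationary $\pi$. Rescaling time shows that its value is $\gamma_\ell\,\sigma(b,b)^{1/(2\ell-1)}$. ∎

**13. Final remarks.**

(a) For volume preserving families and integrated exponents, Theorem 1(a) holds for every $\alpha$, without (D). Indeed, take $\mu$ to be the volume. Then $\nu(\phi_0|_{G=0})=\langle\phi\rangle$ exactly. We may thus subtract $\phi_0|_{G=0}$ instead of $\langle\phi\rangle$ in Proposition 5, and no small divisors occur. For $r\ne c$ we have $\int\tau^r\,dx=0$, so none occur in Proposition 7 either. The central sum is minus the sum of the others. For $C^\infty$ families this extends Theorem 1 of [16] to all orders.

(b) In the dissipative case, a Diophantine condition is necessary. Let $d=1$ and let $\alpha$ be Liouville. Choose reduced fractions with $|\alpha-p_i/q_i|\le q_i^{-4i}$ and $q_{i+1}\ge q_i^2\ge4$. Put
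$$w(y)=\sum_iq_i^{-i}\sin2\pi q_iy,\qquad F_a(x,y)=(\Phi x,\,y+\alpha+aw(y)).$$
Then $w$ is smooth and $L^c=0$. For $q=q_i$ and $a=q^{-2i}$, the $q$-th iterate of the circle map is
$$y\mapsto y+q^{1-3i}\sin2\pi qy+O(q^{2-4i})\pmod 1,$$
with the error measured in $C^1$. For large $i$ there is thus a periodic orbit with exponent $-(2\pi+o(1))q^{1-3i}\le-a^{3/2}$. The product of the measure on this orbit with the volume of $\mathbf T^m$ is an ergodic SRB measure, and its central exponent is not $O(a^2)$.

(c) Suppose that $m_r=2$ and that $K$ is a rotation by an angle $\theta$ with $e^{4i\theta}\ne1$. Identify $\mathcal E_r$ with $\mathbf C$, and write $S_{rr}v=bv+w\bar v$. For $j=1$, the function $\mathcal Lf_*$ is $\mathcal K$-invariant and contains only the harmonics $0,\pm2,\pm4$ of $\arg v$. It is therefore constant, and Proposition 7 suffices, without nondegeneracy. Taking twice (9) for $j=1$ and subtracting (9) for $j=2$ gives
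$$\lambda_{r,1}-\lambda_{r,2}=a^2\sum_{n\in\mathbf Z}e^{-2in\theta}\int d\xi\,(w^\circ\circ F_0^n)\,\overline{w^\circ}+O(a^3).$$
This is the counterpart of the formula of [8] for Schrödinger cocycles.

(d) We have not proved that the series converge, or that the SRB measure in Corollary 10 is unique. We also leave open whether $\lambda_{r,j}=\lambda_r+a^2\Lambda_{r,j}+o(a^2)$ for every degenerate $\Sigma_r$.
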